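\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\norm}{\mathcal N}
\newcommand{\Height}{\mathrm H}
\newcommand{\gera}{\mathfrak a}
\newcommand{\gerb}{\mathfrak b}
\newcommand{\gerc}{\mathfrak c}
\newcommand{\gerp}{\mathfrak p}
\newcommand{\gerq}{\mathfrak q}
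\newcommand{\gerP}{\mathfrak P}
\newcommand{\size}[1]{\overline{|#1|}}

\title{The Growth of Number Fields in Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $t$ be a function of degree at least $2$ on a curve over a number field $K$ of degree $d$, and choose a point $P_\tau$ in each fiber $t^{-1}(\tau)$. Bilu showed that the points above the integers of $K$ of height at most $B$ generate a field of degree at least $e^{cB^d/\log B}$. We find, for every $t$, the order of magnitude of the logarithm of the degree when $\tau$ runs through all elements of $K$ of height at most $B$. It is $B^d/\log B$, $B^{2d}/(\log B)^2$, $B^{2d}/\log B$ or $B^{2d}$, according to the monodromy. For integral $\tau$ we raise Bilu's exponent to $cB^d$ for all covers except one explicit class, where his bound is sharp. For non-abelian covers we raise it to the optimal $cB^d(\log B)^r$, where $r$ is the unit rank.
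\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\textit{Throughout, $K$ is a number field of degree $d$ and unit rank $r$, and $X$ is a smooth, projective, geometrically irreducible curve of genus $\mathbf g$ over $K$.}

\bigskip

Let $t\in K(X)$ have degree $n\ge2$, and choose for each $\tau\in K$ a point $P_\tau\in X(\bar K)$ above $\tau$. By Hilbert's theorem, $K(P_\tau)$ usually has degree $n$ over $K$. How independent of each other are these fields? To measure this, put
$$
\DD(\Omega)=\log\,[K(P_\tau:\tau\in\Omega):K]
$$
for a finite set $\Omega\subset K$. Trivially $\DD(\Omega)\le|\Omega|\log n$. Denote by $\Height(\tau)$ the absolute multiplicative height, and by $\size\tau$ the \textsl{size} of $\tau$, the largest absolute value of its conjugates. We consider three sets:
\begin{gather*}
\calS(B)=\{\tau\in\OO_K:\size\tau\le B\},\qquad
\calH(B)=\{\tau\in\OO_K:\Height(\tau)\le B\},\\
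\calK(B)=\{\tau\in K:\Height(\tau)\le B\}.
\end{gather*}
For $B\ge2$ we have $\calS(B)\subset\calH(B)\subset\calK(B)$ and, see \cite{Ba14,Sc79},
\begin{equation}
\label{ecount}
|\calS(B)|\asymp B^d,\qquad|\calH(B)|\asymp B^d(\log B)^r,\qquad|\calK(B)|\asymp B^{2d}.
\end{equation}
The following bound is due to Dvornicich and Zannier \cite{DZ94} for $K=\Q$, and to Bilu \cite[Theorems 1.3 and 8.1]{Bi16} in general.

\begin{theorem}
\label{tbilu}
For some $c=c(K,\mathbf g,n)>0$ and all large $B$ we have
$$
\DD(\calH(B))\ge\DD(\calS(B))\ge cB^d/\log B.
$$
\end{theorem}

Let $G$ be the geometric monodromy group of $t$, that is, the group of the Galois closure of $\bar K(X)/\bar K(t)$. The \textsl{critical values} are the points of $\PP^1(\bar K)$ above which $t$ ramifies. Let $m_{\max}$ be the largest of their degrees over $K$, the point $\infty$ having degree $1$. We call $t$ \textsl{special} if $G$ is abelian and $m_{\max}=1$.

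For $K=\Q$, Schinzel conjectured that $\DD(\{1,\ldots,N\})\gg N$ unless $t$ is special; see \cite{DZ94} and \cite[Conjecture 1.5]{BL16}. Dvornicich and Zannier confirmed this when some critical value has degree $2$ or $3$ \cite{DZ94}, and for certain groups when $m_{\max}=1$ \cite{DZ95}. Hasson and Obus \cite{HO17} derived the case $m_{\max}\ge2$ from the $abc$ conjecture. The obstacle is that one needs large primes dividing values of a polynomial exactly once. The unconditional theorems on square-free values in the literature reach degree $4$ for polynomials \cite{OA26} and degree $6$ for binary forms \cite{Gr92}.

Our principal result determines the growth on the full set $\calK(B)$, for every cover over every number field. There are four rates of growth.

\begin{theorem}
\label{tmain}
For large $B$, the order of magnitude of $\DD(\calK(B))$ is
\begin{enumerate}
\item $B^d/\log B$, if $t$ is special;
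\item $B^{2d}/(\log B)^2$, if $m_{\max}=1$ and $G$ is nilpotent of class exactly $2$;
\item $B^{2d}/\log B$, if $m_{\max}=2$, the group $G$ is nilpotent of class at most $2$, and the inertia groups above the critical values of degree $2$ are central;
\item $B^{2d}$ in all other cases.
\end{enumerate}
The implied constants depend on $K$, $X$ and $t$, but not on the points $P_\tau$.
\end{theorem}

Over $\Q$, the first three cases are illustrated by $t=u^2$, by $t=(u^2-1)^2$ and by $u^2=t^2+1$. The fourth includes $t=u^3-3u$, and $u^2=f(t)$ for any separable $f$ with an irreducible factor of degree at least $3$.

For integral $\tau$ we sharpen Theorem~\ref{tbilu} as follows.

\begin{theorem}
\label{tint}
There are $c=c(K,\mathbf g,n)>0$ and $B_0=B_0(K,X,t)$ such that, for $B\ge B_0$:
\begin{enumerate}
\item if $t$ is not special, then $\DD(\calH(B))\ge\DD(\calS(B))\ge cB^d$;
\item if $G$ is not abelian, then $\DD(\calH(B))\ge cB^d(\log B)^r$.
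\end{enumerate}
\end{theorem}

The case $K=\Q$ gives Schinzel's conjecture, because the proof uses only positive $\tau$ there. By \eqref{ecount}, the bound for $\calS(B)$ in item~1 and the bound in item~2 are optimal. For special $t$, Theorem~\ref{tmain} shows that Theorem~\ref{tbilu} is optimal. Thus the order of $\DD$ is now known on all three sets, with one exception. If $r>0$ and $t$ is abelian but not special, then we determine $\DD(\calH(B))$ only up to a factor $(\log B)^r$; see Remark~\ref{rgap}.

Since at least $\DD(\Omega)/\log n$ of the fields $K(P_\tau)$ with $\tau\in\Omega$ are distinct, we obtain the following.

\begin{corollary}
The number of distinct fields $K(P_\tau)$ with $\tau\in\Omega$ has order $|\Omega|$ for $\Omega=\calK(B)$ in case~4 of Theorem~\ref{tmain}, for $\Omega=\calS(B)$ if $t$ is not special, and for $\Omega=\calH(B)$ if $G$ is not abelian.
\end{corollary}

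As in \cite{DZ94,Bi16}, we distinguish fibers by their ramification. Two ingredients are added. First, commutators of inertia groups allow two or three primes to do the work of one large prime. Second, we avoid square-free values. It is enough to know that $x-\alpha y$, for a critical value $\alpha$, is rarely of the form $\gamma\beta^\ell$ with small $\gamma$. We prove this by the determinant method of Bombieri--Pila \cite{BP89} and Heath-Brown \cite{HB02}. The idea of applying that method after factoring in $K(\alpha)$ comes from Heath-Brown \cite{HB12} and Reuss \cite{Re15}, and is also used in \cite{OA26}. Here we let $\gamma$ move along a line. This places $\beta$ on a surface whose degree is exponential in the degree of $\alpha$, so that the argument works in every degree.

Sections~\ref{sprel} and~\ref{sdet} are preparatory. Sections~\ref{spow} and~\ref{sprimes} produce the primes that we need, and Section~\ref{sram} relates them to degrees. Both theorems are proved in Section~\ref{sproofs}.

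\section{Preliminaries}
\label{sprel}

\subsection{Conventions}

The number $B$ is always assumed large, and we write
$$
Q=B^d.
$$
Implied constants may depend on the fixed data, and on $\eps$ where it occurs. The symbol $o(1)$ refers to $B\to\infty$. We write $\norm$ for the absolute norm, and extend the size to a norm on $K\otimes\R$.

In a fixed number field $L$, every non-zero ideal $\gera$ has a $\Z$-basis all of whose conjugates have absolute value $\asymp(\norm\gera)^{1/[L:\Q]}$. If $\gera$ is principal, it has a generator with the same property \cite[Lemmas 3.1 and 3.2]{Bi16}. Such bases and generators are called \textsl{reduced}. We freely use the prime ideal theorem and the estimates of Mertens, which remain true when only primes of residue degree $1$ are counted.

\subsection{Pairs of Integers}
\label{sspairs}

Fix a finite set $\calA$ of algebraic integers, a finite Galois extension $E/K$ containing it, and a positive integer $D$. Choose $0<\kappa\le1$ with $\kappa\size\alpha\le1/8$ for all $\alpha\in\calA$, and put
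$$
\calB=\bigl\{(x,y)\in\OO_K^2:\ \size{x-B/2}\le B/8,\quad 0<\size y\le\kappa B\bigr\}.
$$
Then $|\calB|\asymp Q^2$. The \textsl{ratio} of a pair is $x/y$, and its \textsl{content} is the ideal $x\OO_K+y\OO_K$. For $(x,y)\in\calB$ and $\alpha\in\calA$, we have $\Height(x/y)\le B$, and all conjugates of $x$ and of $x-\alpha y$ have absolute value in $[B/4,B]$.

\begin{lemma}
\label{lcontent}
A pair in $\calB$ is determined by its ratio and its content. For $C\ge1$, there are $O(Q^2/C)$ pairs whose content has norm exceeding $C$.
\end{lemma}

\begin{proof}
Two pairs with the same ratio and content differ by a unit factor $u$ with $\size{u-1}\le2/3$, so $u=1$. An ideal $\gerq$ has $O(Q/\norm\gerq)$ non-zero elements of size at most $B$, and $\sum_{\norm\gerq>C}(\norm\gerq)^{-2}\ll1/C$.
\end{proof}

\begin{lemma}
\label{lspace}
Let $\gerq$ be a non-zero ideal of $\OO_K$. Consider a set of pairs in $\calB$ with $\size y\le Y$, any two of which satisfy $xy'-x'y\in\gerq$. Then these pairs have $O(1+(BY)^d/\norm\gerq)$ distinct ratios, the constant depending only on $K$.
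\end{lemma}

\begin{proof}
The numbers $y/x$ have size at most $4Y/B$. Two distinct ones differ in size by at least $(\norm\gerq)^{1/d}B^{-2}$. Now compare volumes in $K\otimes\R$.
\end{proof}

We shall use two kinds of sets $T\subset\calB$ of coprime pairs.
\begin{itemize}
\item A \textsl{family of type $1$} consists of all $(x,y)\in\calB$ with $D\mid x$, where $y$ is one fixed unit with $\size y\le B^{1/10}$. All estimates will be uniform in this unit.
\item The \textsl{family of type $2$} consists of all coprime pairs in $\calB$.
\end{itemize}
The type is denoted by $\sigma$. In type $1$ we have $|T|\sim c_K(B/D)^d$, where $c_K>0$ depends only on $K$. Moreover, if $\gerq$ is prime to $D$ and $\norm\gerq=o(Q)$, then a reduced basis of $\gerq$ shows that every residue class of $x$ modulo $\gerq$ contains
\begin{equation}
\label{eequi}
(1+o(1))\,|T|/\norm\gerq
\end{equation}
pairs of $T$. In type $2$, sieving by small primes and Lemma~\ref{lcontent} give $|T|\sim|\calB|/\zeta_K(2)$. In both cases $|T|\asymp Q^\sigma$.

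\begin{lemma}
\label{lupper}
Let $\alpha\in\calA$ and $L=K(\alpha)$. For a non-zero ideal $\gerc$ of $\OO_L$, the number $\nu(\gerc)$ of pairs in $T$ with $\gerc\mid x-\alpha y$ is $O(1+Q^\sigma/\norm\gerc)$.
\end{lemma}

\begin{proof}
Suppose that there is such a pair, and put $\gerq=\gerc\cap\OO_K$. As $x,y$ are coprime, $y$ is invertible modulo $\gerq$. Hence $\OO_K$ and $\OO_K[\alpha]$ have the same image in $\OO_L/\gerc$, and
\begin{equation}
\label{eindex}
\norm\gerc/\norm\gerq\quad\text{divides}\quad[\OO_L:\OO_K[\alpha]].
\end{equation}
Any two of our pairs satisfy $xy'-x'y\in\gerq$. In type $1$ this means $x\equiv x'\bmod\gerq$, and in type $2$ we apply Lemma~\ref{lspace}.
\end{proof}

We say that $\tau\in K$ \textsl{meets} $\alpha$ at a prime $\gerp$ of $K$ \textsl{with multiplicity} $v\ge1$ if $v_\gerP(\tau-\alpha)=v$ for some prime $\gerP\mid\gerp$ of $K(\alpha)$. Suppose that $\gerP$ has large norm and divides $x-\alpha y$, but not the content of $(x,y)$. Then $x/y$ meets $\alpha$ at $\gerp$ with multiplicity $v_\gerP(x-\alpha y)$, and $\norm\gerp=\norm\gerP$ by the argument giving \eqref{eindex}. We use this without further mention.

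\section{Lemmas on Determinants}
\label{sdet}

The two lemmas of this section are versions of arguments from \cite{BP89,HB02,HB12}. We need them over number fields, so we give proofs.

\begin{lemma}
\label{ldet}
Fix integers $m>k\ge1$ and $\Delta\ge1$, and positive numbers $b,\theta_1,\ldots,\theta_k$ with
\begin{equation}
\label{edet}
\frac k{k+1}(\Delta\theta_1\cdots\theta_k)^{1/k}>b.
\end{equation}
Let $V\subset\PP^{m-1}$ be an irreducible variety over $\bar K$, of dimension $k$ and degree at least $\Delta$. Consider a set of points $(\beta_1:\cdots:\beta_m)\in V$, with non-zero $\beta_i\in\OO_E$ of size $O(B^b)$. Assume that for every embedding $\iota:E\to\bbC$ there are functions $f_1,\ldots,f_m$, holomorphic and $O(1)$ on a polydisc of radius $\gg1$ about $0\in\bbC^k$, such that each of our points satisfies
$$
\iota(\beta_i/\beta_1)=f_i(u_1,\ldots,u_k)\qquad(1\le i\le m)
$$
for some $u_j\ll B^{-\theta_j}$. Then all the points lie on a hypersurface of degree $O(1)$ which does not contain $V$.
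\end{lemma}

\begin{proof}
Let $h$ be a large integer. Either $V$ is the whole space, or a generic linear projection maps it onto a hypersurface of the same degree in $\PP^{k+1}$. Hence there are
$$
R=\binom{h+k+1}{k+1}-\binom{h+k+1-\Delta}{k+1}\sim\frac{\Delta h^k}{k!}
$$
monomials of degree $h$ which are linearly independent on $V$. Evaluate them at any $R$ of our points and form the determinant. It belongs to $\OO_E$.

Apply $\iota$, take out the factor $\iota(\beta_1)^h$ for each point, and expand the remaining entries as power series in $u_1,\ldots,u_k$. In the resulting expansion of the determinant, only choices of $R$ distinct monomials $u_1^{i_1}\cdots u_k^{i_k}$ contribute. The determinant therefore has size $O_h(B^{bhR-\Theta})$, where $\Theta$ is the sum of the $R$ smallest values of $i_1\theta_1+\cdots+i_k\theta_k$ on $\Z_{\ge0}^k$. Counting lattice points in a simplex gives, as $h\to\infty$,
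$$
\Theta\sim\frac k{k+1}(k!R\,\theta_1\cdots\theta_k)^{1/k}R\sim\frac k{k+1}(\Delta\theta_1\cdots\theta_k)^{1/k}hR.
$$
By \eqref{edet} we can fix $h$ with $\Theta>bhR$. For large $B$ all the determinants then vanish. So a non-trivial combination of our monomials vanishes at all the points.
\end{proof}

\begin{lemma}
\label{lcurve}
Let $f\in\bar K[s,w]$ be irreducible of degree $O(1)$, with $\deg_wf\ge2$, and let $1\le U\le B$. Then $f(s,w)=0$ has $O(U^{d/2}Q^\eps)$ solutions with $s\in\OO_K$, $\size s\le U$, $w\in E$ and $\Height(w)\ll B$. The constant does not depend on the coefficients of $f$.
\end{lemma}

\begin{proof}
We may assume that there are $(\deg f)^2+1$ solutions. By B\'ezout's theorem they determine $f$ up to a scalar. By Cramer's rule we may thus take the coefficients in $\OO_E$, of size $B^{O(1)}$. Discard the $O(1)$ solutions with $f'_w=0$.

For any other solution, $w$ and $f'_w(s,w)$ have height $B^{O(1)}$. So there is a set of $O(1)$ rational primes $p\asymp U^{1/2}B^\eps$, unramified in $E$, such that every solution satisfies the following for one of them: at all primes above $p$, the number $w$ is integral and $f'_w(s,w)$ is a unit. The solutions belonging to a given $p$ fall into $O(p^d)$ residue classes modulo $p$. It suffices to show that each class contains $O(1)$ solutions.

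Let $(s_0,w_0)$ be a solution in the class. At each prime above $p$, Hensel's lemma expresses $w$, throughout the class, as a power series in $s-s_0$ with integral coefficients. Evaluate the $2h$ monomials $s^i$ and $s^iw$, where $0\le i<h$, at $2h$ solutions of the class. The determinant is divisible by
$$
p^{0+1+\cdots+(2h-1)}\gg_h U^{h(h-1)}B^{\eps h(2h-1)}.
$$
After clearing the denominators of the numbers $w$, it is an algebraic integer of size at most $U^{h(h-1)}B^{O(h)}$. For a large fixed $h$ it must vanish. Thus the class lies on a curve $f_0(s)+f_1(s)w=0$ of degree at most $h$. Since $\deg_wf\ge2$, B\'ezout's theorem finishes the proof.
\end{proof}

\section{Almost Perfect Powers}
\label{spow}

In this section $T$ is a family of type $\sigma$, the number $\alpha\in\calA$ has degree $m>\sigma$ over $K$, and $\ell$ is a fixed prime number. We put $L=K(\alpha)$ and $\delta=1/(100m)$.

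\begin{theorem}
\label{tpow}
There are $O(Q^{\sigma-\delta})$ pairs $(x,y)\in T$ such that
$$
(x-\alpha y)=\gera\gerb^\ell,\qquad\norm\gera\le Q^{\sigma+\delta},\qquad\norm\gerb>Q^\sigma
$$
for some ideals $\gera,\gerb$ of $\OO_L$.
\end{theorem}

We call these pairs \textsl{solutions}. The proof occupies the rest of the section.

\subsection{The Parameters}

Since $\norm(x-\alpha y)\le Q^m$, there are no solutions unless $m>2\sigma$, which we now assume. We treat separately the $O(\log B)$ ranges $Q^a\le\norm\gera<2Q^a$, where $0\le a\le\sigma+\delta$. Put $A=a/m$.

Multiply $\gerb$ by an integral ideal from a fixed finite set to make it principal, and let $\beta$ be a reduced generator of the product. Then, with a fixed positive integer $D_1$,
\begin{equation}
\label{efact}
D_1(x-\alpha y)=\gamma\beta^\ell,\qquad\gamma,\beta\in\OO_L.
\end{equation}
All conjugates of $\gamma$ have absolute value $\asymp B^A$, and those of $\beta$ have absolute value $\asymp B^{(1-A)/\ell}$. In particular, there are $O(Q^a)$ possible $\gamma$. We fix one such factorization for each solution.

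Subscripts $1,\ldots,m$ will denote conjugates over $K$. With $z=y/x$ and $\xi_i=\beta_i/\beta_1$, we have
\begin{equation}
\label{exi}
\xi_i^\ell=\frac{1-\alpha_iz}{1-\alpha_1z}\cdot\frac{\gamma_1}{\gamma_i}\qquad(2\le i\le m).
\end{equation}
Note that $\size{\alpha_iz}\le1/3$, and that $z$ determines the solution. Put
$$
\theta=\begin{cases}9/10,&\sigma=1,\\1/4,&\sigma=2,\ m=5,\\2/(5m),&\sigma=2,\ m\ge6.\end{cases}
$$
In all cases $\theta>2^{2-m}$. We have $\size z\ll B^{-9/10}$ in type $1$ and $\size z\ll1$ in type $2$. So the solutions can be split into $O(Q^{(\sigma-1)\theta})$ \textsl{clusters}, in each of which $\size{z-z_0}\le B^{-\theta}$ for the value $z_0$ of one of its members.

Let $\pi:\PP^{m-1}\to\PP^{m-1}$ raise every coordinate to the power $\ell$. This map is finite and flat of degree $\ell^{m-1}$. If $V_0$ is irreducible of dimension $k$ and lies in no coordinate hyperplane, then every component of $\pi^{-1}(V_0)$ dominates $V_0$, and
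\begin{equation}
\label{edeg}
\deg\pi^{-1}(V_0)=\ell^{m-1-k}\deg V_0.
\end{equation}

\subsection{A Fixed Coefficient}

\begin{lemma}
\label{lfixed}
A cluster contains $O(1)$ solutions with a given $\gamma$.
\end{lemma}

\begin{proof}
The points $\bigl((1-\alpha_iz)/\gamma_i\bigr)_i$ describe a line $V_0$, and $(\beta_i)_i$ lies on $V=\pi^{-1}(V_0)$. The functions $(1-\alpha_iz)/(1-\alpha_1z)$, for $i\ge2$, are independent modulo $\ell$-th powers in $\bar K(z)$. So $V$ is irreducible, and it has degree $\ell^{m-2}$.

In each complex embedding, the right-hand sides of \eqref{exi} are holomorphic, bounded and non-vanishing functions of $u_1=z-z_0$ on a disc of radius $\gg1$. Split the solutions into $O(1)$ sets according to the branches of the $\ell$-th roots, in all embeddings. To each set apply Lemma~\ref{ldet} with $k=1$, $\theta_1=\theta$ and $b=1/2$. Condition \eqref{edet} holds because $\ell^{m-2}\theta>1$. By B\'ezout's theorem there are $O(1)$ points $(\beta_1:\cdots:\beta_m)$, and each determines $z$.
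\end{proof}

Hence there are $O(Q^{a+(\sigma-1)\theta})$ solutions in our range. If $\sigma=2$ and $m=5$, then $a\le1$ because $\norm\gerb>Q^2$, and this bound suffices. In the other cases it suffices when $a\le0.95\sigma$. The lemma also disposes of the $O(Q^{a/2})$ numbers $\gamma$ with $K(\gamma)\ne L$. From now on we assume that
\begin{equation}
\label{erange}
m\ge3\sigma,\qquad A\ge0.95\,\sigma/m,\qquad K(\gamma)=L.
\end{equation}

\subsection{A Coefficient Moving on a Line}

Put $\mu=0.9/m$ and $U=B^{A-\mu}$. Among the $\gamma$ which occur, choose a maximal set of numbers $\omega$, no two of which differ by an element of $\OO_K$ of size at most $U$. The sets $\{\omega+s:s\in\OO_K,\ \size s\le U/2\}$ are disjoint and consist of integers of size $O(B^A)$. So there are $O(Q^aU^{-d})$ numbers $\omega$. Every $\gamma$ has the form
\begin{equation}
\label{eline}
\gamma=\omega+s,\qquad s\in\OO_K,\quad\size s\le U.
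\end{equation}

\begin{proposition}
\label{pline}
For a given $\omega$, a cluster contains $O(U^{d/2}Q^\eps)$ solutions satisfying \eqref{eline}.
\end{proposition}

This implies Theorem~\ref{tpow}. Indeed, summing over $\omega$ and over the clusters, we get $O(Q^{e+\eps})$ solutions, where by \eqref{erange}
$$
e=a-\frac{A-\mu}2+(\sigma-1)\theta\le a-\frac1{40m}\le\sigma-\frac32\delta.
$$

\subsection{Proof of Proposition~\ref{pline}}

The conjugates $\omega_i$ are distinct. Put $\phi_i=(1-\alpha_iz)/(s+\omega_i)$. Let $\Sigma$ be the affine surface with coordinates $s,z,\xi_2,\ldots,\xi_m$ given by $\xi_i^\ell=\phi_i/\phi_1$, over the part of the $(s,z)$-plane where all $\phi_i$ are finite and non-zero. It is irreducible by Kummer theory. Our solutions give points of $\Sigma$.

Let $V_0$ be the closure of the image of $(s,z)\mapsto(\phi_1:\cdots:\phi_m)$. The $\phi_i$ are linearly independent, since they have distinct poles. So $V_0$ lies in no hyperplane. It is irreducible and contains a line, and $m\ge3$, so it is a surface. A non-degenerate surface in $\PP^{m-1}$ has degree at least $m-2$. The image of $\Sigma$ under $(1:\xi_2:\cdots:\xi_m)$ is dense in $V=\pi^{-1}(V_0)$. Hence $V$ is irreducible, and by \eqref{edeg} its degree is at least $\Delta=(m-2)\ell^{m-3}$.

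In each embedding, $\phi_i/\phi_1$ is a holomorphic, bounded and non-vanishing function of $u_1=z-z_0$ and $u_2=s/B^A$ on a polydisc of radius $\gg1$. After fixing the branches as before, we apply Lemma~\ref{ldet} with
$$
k=2,\qquad\theta_1=\theta,\qquad\theta_2=\mu,\qquad b=(1-0.95\,\sigma/m)/\ell.
$$
Condition \eqref{edet} follows from
$$
(m-2)2^{m-1}\theta\mu>\tfrac94(1-0.95\,\sigma/m)^2.
$$
For $\sigma=1$ and $m=3$, the left side is $1.08$ and the right side is less than $1.06$. For $\sigma=1$ and $m\ge4$, the left side exceeds $3$. For $\sigma=2$ the inequality reads $(m-2)2^{m-1}>6.25(m-1.9)^2$. This is $128>105.0625$ for $m=6$, and it follows by induction for larger $m$.

Thus our points lie on $O(1)$ irreducible curves $W\subset\Sigma$ of degree $O(1)$. Fix one of them. By Lemma~\ref{lfixed} we may count either solutions or values of $s$. In particular, we may assume that neither $s$ nor $z$ is constant on $W$.

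If one of the functions $z,\xi_2,\ldots,\xi_m$ on $W$ does not belong to $\bar K(s)$, then Lemma~\ref{lcurve}, with this function as $w$, gives the required bound.

Otherwise $1/z=F(s)$ on $W$, where $F$ is a rational function of some degree $q$ with $1\le q\ll1$, and all the functions
$$
\frac{F-\alpha_i}{F-\alpha_j}\cdot\frac{s+\omega_j}{s+\omega_i}
$$
are $\ell$-th powers in $\bar K(s)$. Let $s_0\in\PP^1$ be a zero of $F-\alpha_i$ other than $-\omega_i$. Choosing $j\ne i$ with $s_0\ne-\omega_j$, we see that its order is divisible by $\ell$. So $F^{-1}(\alpha_i)$ has at most $(q+1)/2$ points, and it contributes at least $(q-1)/2$ to the total ramification $2q-2$ of $F$.

\medskip

\textsl{The case $q\ge2$.} Then $m\le4$, and so $\sigma=1$ by \eqref{erange}. Moreover, $F$ is not a polynomial: otherwise infinity would contribute a further $q-1$, forcing $m\le2$. Write $F=f/g$ with coprime polynomials, $g$ being non-constant. We may assume that $2q+1$ values of $s$ occur. The corresponding linear equations $yf(s)=xg(s)$ determine $(f,g)$ up to a scalar. So we may take $f,g\in\OO_K[s]$, with coefficients of size $B^{O(1)}$. In type $1$ the ratio $x/y$ is an integer. Hence $g(s)$ divides $f(s)$, and therefore divides the resultant of $f$ and $g$. A non-zero integer of size $B^{O(1)}$ has $O(Q^\eps)$ divisors of size $B^{O(1)}$. So there are $O(Q^\eps)$ values of $s$.

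\medskip

\textsl{The case $q=1$.} The zero of $F-\alpha_i$ is simple, so it equals $-\omega_i$. Hence all $\xi_i$ are constant on $W$. Fix one solution $(x,y)$ on $W$, and let $(x',y')$ be any other. Then $\beta'=c\beta$ with $c\in K$. The denominator ideal of $c$ divides $\beta$. Being an ideal of $K$, it divides every $D_1(x-\alpha_iy)$. As $x,y$ are coprime, it divides $D_1(\alpha_1-\alpha_2)$, and hence a fixed positive integer $D_2$. It follows that $\beta$ divides $D_2\beta'$, and so divides $D_1D_2(x'-\alpha y')$. Since $\norm\beta>Q^\sigma$, Lemma~\ref{lupper} leaves $O(1)$ possibilities for $(x',y')$. \qed

\section{Large Prime Divisors}
\label{sprimes}

\subsection{One Prime}

We combine Theorem~\ref{tpow} with Chebyshev's method. In type $2$, the treatment of the lattices follows the idea of Greaves \cite{Gr71} and Daniel \cite{Da99}.

\begin{theorem}
\label{tone}
Let $T$ be a family of type $\sigma$, let $\alpha\in\calA$ have degree $m>\sigma$ over $K$, and let $\ell$ be a prime number. For at least $|T|/(300m)$ pairs in $T$, the ratio meets $\alpha$ at a prime of norm exceeding $Q^\sigma$, with multiplicity not divisible by $\ell$.
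\end{theorem}

\begin{proof}
Let $\gera(x,y)$ be the part of the ideal $(x-\alpha y)$ composed of primes of norm at most $Q^\sigma$. We claim that
\begin{equation}
\label{echeb}
\sum_{(x,y)\in T}\log\norm\gera(x,y)\le(\sigma+o(1))\,|T|\log Q.
\end{equation}
Granting this, a proportion at least $\delta/(\sigma+\delta)-o(1)$ of the pairs have $\norm\gera(x,y)\le Q^{\sigma+\delta}$, where $\delta=1/(100m)$. For them the complementary factor is non-trivial, because $\norm(x-\alpha y)\gg Q^{\sigma+1}$. By Theorem~\ref{tpow}, this factor is an $\ell$-th power for only $o(|T|)$ of them. The theorem follows.

The left side of \eqref{echeb} is the sum of $\nu(\gerP^j)\log\norm\gerP$ over $j\ge1$ and over the primes $\gerP$ of $K(\alpha)$ with $\norm\gerP\le Q^\sigma$ and $\norm\gerP^j\le Q^m$. Put $\calL=\log Q$. By Lemma~\ref{lupper}, the terms with $j\ge2$ contribute $O(Q^\sigma)$. The terms with $j=1$ and $\norm\gerP\notin[\calL,Q^\sigma/\calL^3]$ contribute $O(Q^\sigma\log\calL)$. In the remaining terms we may assume that $\gerP$ has degree $1$ over $K$. By the estimate of Mertens, it is enough to prove that
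\begin{equation}
\label{enu}
\nu(\gerP)\le(1+o(1))\,|T|/\norm\gerP
\end{equation}
uniformly, apart from primes whose total contribution is $O(Q^\sigma)$. In type $1$ this follows from \eqref{eequi}.

In type $2$, the condition $\gerP\mid x-\alpha y$ defines an $\OO_K$-submodule $\Lambda\subset\OO_K^2$ of index $\norm\gerP$. Let $\lambda_1\le\cdots\le\lambda_{2d}$ be its successive minima for the size. Any $d+1$ vectors independent over $\Q$ include two that are independent over $K$. Multiplying these by a basis of $\OO_K$, we get $\lambda_{2d}\ll\lambda_{d+1}$. Minkowski's second theorem now gives
\begin{equation}
\label{emink}
(\lambda_1\lambda_{2d})^d\ll\norm\gerP.
\end{equation}

Call $\gerP$ \textsl{skew} if $\lambda_1^d\le\calL\,\norm\gerP/Q$. This forces $\norm\gerP\ge Q/\calL$. A non-zero vector of size at most $B$ belongs to $\Lambda$ for only $O(1)$ primes of such norm, because $x-\alpha y\ne0$. So there are $O((\calL Z/Q)^2)$ skew primes with $Z<\norm\gerP\le2Z$, and by Lemma~\ref{lupper} they contribute $O(\calL^3Z)$. Summing over dyadic $Z\le Q^2/\calL^3$ gives $O(Q^2)$.

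If $\gerP$ is not skew, then $\lambda_{2d}\ll B\calL^{-1/d}$ by \eqref{emink}. Hence $\Lambda\cap\calB$ has $(1+o(1))|\calB|/\norm\gerP$ points, and these are equidistributed modulo any fixed ideal of $\OO_K$. For every fixed $C$, the proportion of coprime pairs among them is therefore at most $\prod_{\norm\gerp\le C}(1-\norm\gerp^{-2})+o(1)$. Letting $C\to\infty$ we obtain \eqref{enu}.
\end{proof}

\subsection{Several Primes}

\begin{proposition}
\label{ptwo}
Let $\alpha_1,\alpha_2\in\calA$ be distinct, of degrees $m_1\ge m_2$ over $K$, and let $\ell$ be a prime number. There is $\eta>0$, depending only on $m_1$, such that every family $T$ of type $1$ contains at least $\eta|T|$ pairs with the following property. The ratio meets $\alpha_1$ at a prime $\gerp_1$ with multiplicity not divisible by $\ell$, and meets $\alpha_2$ at a prime $\gerp_2\ne\gerp_1$ with multiplicity $1$, where
$$
\norm\gerp_1,\ \norm\gerp_2>Q^\eta,\qquad\norm(\gerp_1\gerp_2)>Q^{1+\eta}.
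$$
\end{proposition}

\begin{proof}
Suppose that $m_1=1$. Counting multiplicities, $x-\alpha_iy$ has at most one prime factor with $Q^{0.55}<\norm\gerp\le Q^{0.99}$. By \eqref{eequi}, it has one for a proportion $\log(9/5)+o(1)>0.58$ of the pairs. So both numbers have such a factor for a proportion at least $0.16$. The two primes are distinct, as they are too large to divide $\alpha_1-\alpha_2$. We may take $\eta=1/10$.

Suppose that $m_1\ge2$. Theorem~\ref{tone} provides $\gerp_1$, of norm exceeding $Q$, for a proportion $1/(300m_1)$ of the pairs. To find $\gerp_2$ we use Tur\'an's variance argument. Count the primes $\gerP$ of $K(\alpha_2)$ with
$$
Q^\eta<\norm\gerP\le Q^{1/5},\qquad v_\gerP(x-\alpha_2y)=1.
$$
By \eqref{eindex}, they have degree $1$ over $K$ and lie over distinct primes of $K$. By \eqref{eequi}, their number has mean $\lambda+o(1)$ and mean square at most $\lambda^2+\lambda+o(1)$, where $\lambda=\log(1/(5\eta))$. So it vanishes for a proportion at most $1/\lambda+o(1)$ of the pairs. It remains to take $\eta$ so small that $\eta$ and $1/\lambda$ are at most $1/(900m_1)$.
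\end{proof}

\begin{proposition}
\label{plow}
Let $k\in\{1,2\}$, and let $\alpha_1,\ldots,\alpha_k\in\calA$ be distinct, each of degree $2/k$ over $K$.
\begin{enumerate}
\item There are $\gg Q^2/(\log Q)^k$ ratios of pairs in $\calB$ which meet each $\alpha_i$ with multiplicity $1$ at a prime $\gerp_i$. Here the $\gerp_i$ are distinct, their norms exceed a fixed positive power of $Q$, and $\prod_i\norm\gerp_i\gg Q^2$.
\item Let $\alpha_{k+1}\in\calA$ have degree at most $2$ and be conjugate over $K$ to none of $\alpha_1,\ldots,\alpha_k$. Then $\gg Q^2$ ratios have the same property with respect to $\alpha_1,\ldots,\alpha_{k+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $(x,y)\mapsto(x-\alpha_iy)_{i\le k}$ identifies $\OO_K^2$ with a subgroup of finite index in $\prod_{i\le k}\OO_{K(\alpha_i)}$. Let $\eps>0$ be small and $Z>Q^{1/k}$. For $i\le k$ take a prime $\gerP_i$ of $K(\alpha_i)$, of degree $1$ over $K$, with
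$$
Z<\norm\gerP_i\le\eps Q^{2/k},
$$
and with $\gerP_1\ne\gerP_2$ if $k=2$. The conditions $\gerP_i\mid x-\alpha_iy$ define a lattice of index at most $\prod\norm\gerP_i$. Reduced bases of the $\gerP_i$ give $2d$ independent vectors of this lattice, of size at most a constant times $\eps^{k/(2d)}B$. So, if $\eps$ is fixed small enough, the lattice has $\gg Q^2/\prod\norm\gerP_i$ points in $\calB$.

Since $\norm(x-\alpha_iy)\le Q^{2/k}<Z^2$, such a point determines $\gerP_i$, and $v_{\gerP_i}(x-\alpha_iy)=1$. Moreover, $\gerP_i$ does not divide the content. For $k=1$ this is because $\norm x\le Q<Z$. For $k=2$ it is because $\gerP_1\gerP_2$ divides neither $x-\alpha_1y$ nor $x-\alpha_2y$.

Take $Z=\eps Q^{2/k}/2$ and sum over the primes. We get $\gg Q^2/(\log Q)^k$ pairs. The content of each divides $(x-\alpha_1y)\gerP_1^{-1}$, so it has bounded norm. Lemma~\ref{lcontent} now gives item~1.

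Next take $Z=Q^{2/k-\eta}$ with a small $\eta>0$. We get at least $c_1\eta^2Q^2$ pairs, where $c_1>0$ does not depend on $\eta$. Let $m\le2$ be the degree of $\alpha_{k+1}$. An ideal of $K(\alpha_{k+1})$ has $O(1)$ generators with all conjugates of absolute value $\asymp B$. So it equals $(x-\alpha_{k+1}y)$ for $O(Q^{2-m})$ pairs in $\calB$.

By Friedlander \cite{Fr72}, for fixed $u\ge1$ the proportion of ideals of norm at most $N$ having no prime factor of norm exceeding $N^{1/u}$ tends to Dickman's function $\varrho(u)$ as $N\to\infty$. We have $\varrho(u)\ll u^{-3}$. Also, only $o(Q^m)$ ideals of norm at most $Q^m$ are divisible by the square of a prime of norm exceeding $Q^{3\eta}$. Hence, apart from $(O(\eta^3)+o(1))Q^2$ pairs, some prime of norm exceeding $Q^{3\eta}$ divides $x-\alpha_{k+1}y$ exactly once.

Fix $\eta$ small, and then discard the pairs whose content has norm exceeding a large constant. By Lemma~\ref{lcontent}, $\gg Q^2$ ratios remain. The product of the $k+1$ norms exceeds $Q^{2+\eta}$. Finally, $\gerp_{k+1}\ne\gerp_i$ for $i\le k$, since otherwise this prime would divide the non-zero resultant of the minimal polynomials of $\alpha_{k+1}$ and $\alpha_i$.
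\end{proof}

\section{Ramification and Commutators}
\label{sram}

We return to the function $t$. Let $M\le2\mathbf g+2n-2$ be the number of its critical values. By the Riemann existence theorem, $G$ is generated by elements $g_\alpha\ne1$, one for each critical value $\alpha$, where $g_\alpha$ generates an inertia group above $\alpha$. Their product in a suitable order is $1$. Hence \textsl{any one of them can be omitted from the generating set}. We write $N(g)$ for the normal closure of $g$ in $G$, and $N_\alpha=N(g_\alpha)$.

Choose the Galois extension $E/K$ so that the critical values, the Galois closure of the cover, its map to $X$ and the action of $G$ are all defined over $E$. Put $\Gamma=\mathrm{Gal}(\bar K/E)$, and view $G$ as a transitive permutation group of degree $n$. For non-critical $\tau\in K$, the group $\Gamma$ acts on $t^{-1}(\tau)$ through a homomorphism $\rho_\tau:\Gamma\to G$.

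Call $\tau$ \textsl{generic} if it is non-critical and $\rho_\tau$ is onto. The other elements of $K$ form a thin set, see \cite[Section 4]{Bi16}. By \cite[Section 9.7]{Se97},
\begin{equation}
\label{ethin}
\text{$O(B^d)$ of them lie in $\calK(B)$, and $O(B^{d/2})$ lie in $\calS(B)$.}
\end{equation}

We use the following theorem of Beckmann \cite{Be91}; see also \cite[Section 2]{Le16} and Gillibert's appendix to \cite{Bi16}.

\begin{theorem}
\label{tbeck}
There is a finite set $S$ of primes of $E$ with the following property. Let $\gerP\notin S$, let $I\subset\Gamma$ be an inertia group above $\gerP$, and let $\tau\in K$ be non-critical. If $\tau$ is not congruent modulo $\gerP$ to a critical value, then $\rho_\tau(I)=1$. If it is congruent to the critical value $\alpha$, then $\rho_\tau(I)$ is conjugate to $\langle g_\alpha^v\rangle$. Here $v=v_\gerP(\tau-\alpha)$, or $v=v_\gerP(1/\tau)$ if $\alpha=\infty$.
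\end{theorem}

\subsection{The Lower Bound}

In this subsection we assume that the finite critical values are algebraic integers, and we take them as the set $\calA$ of Subsection~\ref{sspairs}. For normal subgroups $H_i$ of a group and $k\le3$, we write $[H_1,\ldots,H_k]$ for $H_1$, $[H_1,H_2]$ or $[[H_1,H_2],H_3]$.

Let $\tau$ be generic. A \textsl{witness} for $\tau$ is a sequence of $k\le3$ distinct primes $\gerp_1,\ldots,\gerp_k$ of $K$, unramified in $E$ and not below $S$, with two properties: $\tau$ meets some $\alpha_i\in\calA$ at $\gerp_i$ with multiplicity $v_i$, and
$$
[N(g_{\alpha_1}^{v_1}),\ldots,N(g_{\alpha_k}^{v_k})]\ne1.
$$
The \textsl{norm} of the witness is $\norm(\gerp_1\cdots\gerp_k)$.

\begin{proposition}
\label{pwit}
Let $\Omega$ be a set of generic ratios of pairs in $\calB$ with $\size y\le Y$. Suppose that each of them has a witness of norm at least $\eps(BY)^d$. Then $\DD(\Omega)\ge c|\Omega|$, where $c>0$ depends only on $K$, $M$ and $\eps$.
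\end{proposition}

\begin{proof}
For a prime $\gerP$ of $E$, let $I_\gerP$ be the normal subgroup of $\Gamma$ generated by the inertia groups above $\gerP$. Given $\tau\in\Omega$ and its witness, choose primes $\gerP_i\mid\gerp_i$ of $E$ with $v_{\gerP_i}(\tau-\alpha_i)=v_i$, and put
$$
J_\tau=[I_{\gerP_1},\ldots,I_{\gerP_k}].
$$
Since $\rho_\tau$ is onto, Theorem~\ref{tbeck} gives $\rho_\tau(I_{\gerP_i})=N(g_{\alpha_i}^{v_i})$. So $\rho_\tau(J_\tau)$ is a non-trivial normal subgroup of the transitive group $G$. Such a subgroup has no fixed point. Thus $J_\tau$ moves $P_\tau$.

Suppose that $\tau'\in\Omega$ and $\rho_{\tau'}(J_\tau)\ne1$. Then $\rho_{\tau'}(I_{\gerP_i})\ne1$ for \textsl{every} $i$. So $\tau'$ is congruent to a critical value modulo each $\gerP_i$. There are at most $M^3$ choices for these critical values. Two pairs corresponding to the same choice satisfy $xy'-x'y\in\gerp_1\cdots\gerp_k$. By Lemma~\ref{lspace}, there are at most $C=C(K,M,\eps)$ such $\tau'$.

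Now pick $\tau_1\in\Omega$ and delete all $\tau'$ with $\rho_{\tau'}(J_{\tau_1})\ne1$. Pick $\tau_2$ among the remaining elements, and continue. We obtain at least $|\Omega|/C$ elements $\tau_j$. The group $J_{\tau_j}$ moves $P_{\tau_j}$ and fixes every $P_{\tau_i}$ with $i>j$. So, if we adjoin these points to $K$ in reverse order, the degree at least doubles at each step.
\end{proof}

\subsection{The Upper Bound}

\begin{proposition}
\label{pup}
In cases 1--3 of Theorem~\ref{tmain} we have
$$
\DD(\calK(B))\ll\frac{Q^{m_{\max}}}{\log Q}+\frac{Q^2}{(\log Q)^2}.
$$
The second term can be omitted when $G$ is abelian.
\end{proposition}

\begin{proof}
Let $\Phi$ be the image of $\Gamma$ in $\prod_\tau G$, the product being over the non-critical $\tau\in\calK(B)$. Then $\DD(\calK(B))\le\log|\Phi|+O(1)$. The group $\Phi$ has class at most $2$ and exponent dividing $|G|$.

Suppose that such a $\tau$ is congruent to a critical value of degree $m$ modulo a prime above $\gerp$. Evaluating the minimal polynomial at $\tau$ (or using $1/\tau$ for the value $\infty$), we see that $\norm\gerp\ll Q^m$. There are $O(Q^m/\log Q)$ such primes. By Kummer theory, an abelian extension of $E$ of exponent dividing $|G|$, unramified outside $s$ finite primes, has degree $e^{O(s+1)}$. With Theorem~\ref{tbeck} this gives
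$$
\log|\Phi/[\Phi,\Phi]|\ll Q^{m_{\max}}/\log Q.
$$

Let $\bar\Phi$ be the image of $\Phi$ in $\prod_\tau G/Z(G)$, where $Z(G)$ is the center. It is abelian. Outside $S$, only critical values of degree $1$ cause ramification in the corresponding extension. So $\bar\Phi$ is generated by $s\ll Q/\log Q$ elements. The kernel of $\Phi\to\bar\Phi$ is central. Hence $[\Phi,\Phi]$ is an abelian group of bounded exponent, generated by the commutators of lifts of these $s$ elements. Thus $\log|[\Phi,\Phi]|\ll s^2$. If $G$ is abelian, then $[\Phi,\Phi]=1$.
\end{proof}

\section{Proofs of the Main Results}
\label{sproofs}

The primes produced in Section~\ref{sprimes} have norms tending to infinity with $B$. So they are unramified in $E$ and do not lie below $S$.

\subsection{Proof of Theorem~\ref{tmain}}

The upper bounds follow from Proposition~\ref{pup} and \eqref{ecount}. The lower bound in case~1 follows from Theorem~\ref{tbilu}.

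Composing $t$ with an element of $\mathrm{PGL}_2(K)$ changes heights by a bounded factor. We may therefore assume that all critical values are finite and are algebraic integers. We shall apply Proposition~\ref{pwit} with $Y=B$. By \eqref{ethin}, only $O(Q)$ ratios are not generic, and we discard them. It remains to find enough ratios with a witness of norm $\gg Q^2$.

In case~2 there are distinct critical values $\alpha_1,\alpha_2\in K$ with $[N_{\alpha_1},N_{\alpha_2}]\ne1$. Item~1 of Proposition~\ref{plow}, with $k=2$, gives $\gg Q^2/(\log Q)^2$ ratios. In case~3 the same item, with $k=1$ and a critical value of degree $2$, gives $\gg Q^2/\log Q$ ratios.

In case~4 there are three possibilities, and each gives $\gg Q^2$ ratios.
\begin{itemize}
\item \textsl{Some critical value $\alpha$ has degree at least $3$.} Let $\ell$ be a prime dividing the order of $g_\alpha$. Then $g_\alpha^v\ne1$ whenever $\ell\nmid v$. Apply Theorem~\ref{tone} to the family of type $2$.

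\item \textsl{We have $m_{\max}=2$, and $g_{\alpha_1}$ is not central for some $\alpha_1$ of degree $2$.} Omit the conjugate of $\alpha_1$ from the generating set. We find a critical value $\alpha_2$, different from $\alpha_1$ and from its conjugate, such that $g_{\alpha_2}$ does not commute with $g_{\alpha_1}$. Apply item~2 of Proposition~\ref{plow} with $k=1$.

\item \textsl{We have $m_{\max}\le2$, and $g_\alpha$ is central for all $\alpha$ of degree $2$, but $[G,G]$ is not central.} Choose $\alpha_3$ such that $g_{\alpha_3}$ does not centralize $[G,G]$. The other $g_\alpha$ generate $G$. Hence $[G,G]$ is the product of the groups $[N_{\alpha_1},N_{\alpha_2}]$ with $\alpha_1,\alpha_2,\alpha_3$ distinct. For one of these, $[N_{\alpha_1},N_{\alpha_2},N_{\alpha_3}]\ne1$. None of the three $g_{\alpha_i}$ is central, so the $\alpha_i$ belong to $K$. Apply item~2 of Proposition~\ref{plow} with $k=2$.
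\end{itemize}
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{tint}}

Choose a positive integer $D$ such that the finite critical values of $Dt$ are algebraic integers, and work with $Dt$. If $(x,y)$ belongs to a family of type $1$, then the fiber of $Dt$ above $x/y$ is the fiber of $t$ above $(x/D)/y$. This number lies in $\calH(B/D)$, and it lies in $\calS(B/D)$ if $y=1$. Recall that each family has $(c_K+o(1))(B/D)^d$ elements. We prove the theorem with $B/D$ in place of $B$.

Suppose first that $G$ is abelian and $t$ is not special. Then some critical value $\alpha$ has degree at least $2$. Apply Theorem~\ref{tone} to the family $T$ with $y=1$, with $\ell$ dividing the order of $g_\alpha$. In view of \eqref{ethin}, at least $|T|/(400M)$ ratios are generic and have a witness of norm exceeding $Q$. Proposition~\ref{pwit} with $Y=1$ gives item~1.

Now suppose that $G$ is not abelian. It is generated by the $g_\alpha$ with finite $\alpha$. So two of these, $g_{\alpha_1}$ and $g_{\alpha_2}$, do not commute. Number them so that the degree of $\alpha_1$ is at least that of $\alpha_2$. The centralizer of $N_{\alpha_2}$ is a normal subgroup not containing $g_{\alpha_1}$. Let $\ell$ be a prime dividing the order of $g_{\alpha_1}$ modulo this centralizer. Then
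$$
[N(g_{\alpha_1}^v),N_{\alpha_2}]\ne1\qquad\text{whenever }\ell\nmid v.
$$
Let $\eta$ be as in Proposition~\ref{ptwo}, decreased if necessary so that $\eta\le1/(10d)$. That proposition gives at least $\eta|T|$ ratios in each family $T$ of type $1$. Those which are generic have a witness of norm exceeding $Q^{1+\eta}$. Taking $y=1$, we obtain item~1 as before.

For item~2 we use all units $y$ with $\size y\le Y=B^\eta$. By Dirichlet's theorem there are at least $c(K,\eta)(\log B)^r$ of them. By Lemma~\ref{lcontent}, the corresponding families have pairwise disjoint sets of ratios. Since $\size{y^{-1}}\le Y^{d-1}$, these ratios are integers of size at most $B^{3/2}$. By \eqref{ethin}, only $O(Q^{3/4})$ of them are not generic. As $(BY)^d=Q^{1+\eta}$, Proposition~\ref{pwit} applies to the generic ratios found in all these families together. This gives item~2.

In each case the resulting constant $c$ depends only on $K$ and on $M\le2\mathbf g+2n-2$. \qed

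\begin{remark}
\label{rgap}
We expect item~2 to hold for every non-special $t$, but we have not proved this. By the argument above, it would suffice to replace $Q$ by $Q^{1+\eta}$ in Theorem~\ref{tone} for $\sigma=1$. Over $\Q$, prime factors of this magnitude are now known to occur for a positive proportion of the values of any irreducible non-linear polynomial, by work of Hu and of Lee; see \cite{Lee26}. That result does not control their multiplicity.
\end{remark}

\end{document}
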